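\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=1.2in]{geometry}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\rb}{\overline{\rho}}
\newcommand{\zb}{\overline{\zeta}}
\newcommand{\Lb}{\overline{\Lambda}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Char}{Char}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}
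\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\aug}{aug}
\DeclareMathOperator{\Sha}{Sha}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\title[Kato's main conjecture for $p=2$]{Kato's main conjecture for residually dihedral newforms at the prime $p=2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a newform of weight $2$, of any level and character, whose Galois representation modulo $2$ is irreducible and induced from an imaginary quadratic field. We prove Kato's main conjecture for $f$ at $p=2$, and we show that both sides have $\mu$-invariant zero. Nothing is assumed about the behaviour of $f$ at $2$. For every elliptic curve over $\Q$ with negative discriminant and no rational point of order $2$, this gives the $2$-part of the Birch and Swinnerton-Dyer formula in analytic rank zero over every abelian number field. Using a recent preprint of OpenAI, we also obtain the main conjecture for every elliptic curve $E/\Q$ with $\Gal(\Q(E[2])/\Q)\cong S_3$ and $\sqrt2\notin\Q(E[2])$.
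\end{abstract}
\maketitle
\noindent key words: zeta elements, modular symbols, $\mu$-invariant, Iwasawa main conjecture.

\section{Introduction}

Let $\Q_\infty$ be the cyclotomic $\Z_2$-extension of $\Q$ and $\Gamma=\Gal(\Q_\infty/\Q)$. We fix embeddings of $\overline{\Q}$ into $\CC$ and $\overline{\Q}_2$, and we write $c$ for complex conjugation. Let $f=\sum a_nq^n$ be a newform. All newforms in this paper are normalized and of weight $2$, with arbitrary level and character.

Let $\cF$ be a finite extension of $\Q_2$ containing the $a_n$, which we enlarge when necessary. Let $\cO$ be its ring of integers, $\varpi$ a uniformizer and $k=\cO/\varpi$. We denote by $V_f$ the two-dimensional Galois representation over $\cF$ on which the arithmetic Frobenius at a good prime $\ell$ has trace $a_\ell$. Let $T=T_f$ be a stable lattice and $\rb_f=T/\varpi$. By irreducible we always mean absolutely irreducible.

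Let $S$ be a finite set of primes containing $2$ and the divisors of the level. Let $G_S$ be the Galois group of the maximal extension of $\Q$ unramified outside $S$ and $\infty$. Put $\Lambda=\cO[[\Gamma]]\cong\cO[[X]]$ and $\bT=T\otimes_\cO\Lambda$, where $g\in G_S$ acts on $\Lambda$ by the inverse of its image in $\Gamma$. We define
\[
\bH^1(T)=H^1(G_S,\bT),\qquad \bH^2(T)=\ker\big(H^2(G_S,\bT)\to H^2(\RR,\bT)\big).
\]
Kato \cite{Ka} proved that these $\Lambda$-modules have rank $1$ and $0$. If $\rb_f$ is irreducible, his Euler system gives an element $z_f\in\bH^1(T)$, well defined up to $\cO^\times$, which encodes the values $L(f,\chi,1)$ for the characters $\chi$ of $\Gamma$ (see section 2). By the \emph{main conjecture for $f$} we mean the equality of ideals of $\Lambda$
\[
\Char(\bH^2(T))=\Char(\bH^1(T)/\Lambda z_f).
\]
After inverting $2$, this equality for $f$ and for its twist by the character of $\Q(i)$ is \cite[Conjecture 12.10]{Ka}. Our main result is the following.

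\begin{theorem}\label{main}
The main conjecture holds for $f$, and both sides are prime to $2$, in each of the following cases.
\begin{itemize}
\item[a)] $\rb_f$ is irreducible and induced from an imaginary quadratic field.
\item[b)] $f$ is the twist, by a Dirichlet character of $2$-power order, of the newform of an elliptic curve $E/\Q$ with $\Gal(\Q(E[2])/\Q)\cong S_3$ and $\sqrt2\notin\Q(E[2])$.
\end{itemize}
\end{theorem}

The curves in b) have density one among all elliptic curves over $\Q$, and their reduction at $2$ may be ordinary, supersingular, multiplicative or additive. If the discriminant of $E$ is negative, then b) is contained in a). If it is positive, our proof uses the rank zero case of \cite[Theorem 1.1]{OA}, which is a preprint. Nothing else in this paper depends on that preprint.

Condition a) is stable under twisting by arbitrary Dirichlet characters. This has the following consequence.

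\begin{corollary}\label{bsd}
Let $E/\Q$ be an elliptic curve with negative discriminant and $E(\Q)[2]=0$, and let $\LL$ be any abelian number field. Then $L(E/\LL,1)\ne0$ if and only if the $2^\infty$-Selmer group of $E/\LL$ is finite. In this case the $2$-part of the Birch and Swinnerton-Dyer formula holds for $E/\LL$. The same is true for the curves in Theorem \ref{main} b) if $[\LL:\Q]$ is a power of $2$.
\end{corollary}

Much of the proof makes no use of the dihedral hypothesis.

\begin{theorem}\label{general}
Assume that $\rb_f$ is irreducible and not induced from $\Q(\sqrt2)$.
\begin{itemize}
\item[i)] $\bH^2(T)$ and $\bH^1(T)/\Lambda z_f$ are finitely generated over $\cO$.
\item[ii)] Assume further that $\rb_f(c)\neq1$ and that $\rb_f|_{G_{\Q_2}}$ is not a sum of two distinct unramified characters. If the main conjecture holds for $f$, then it holds for every newform $g$ with $\rb_g\cong\rb_f$.
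\end{itemize}
\end{theorem}

Main conjectures at $p=2$ are well understood when elliptic units are available. Building on Rubin \cite{Ru}, Johnson-Leung and Kings \cite{JLK} proved the two-variable conjecture for imaginary quadratic fields at all primes, and M\"uller \cite{Mu} proved the conjecture for the split prime $\Z_2$-extension of any abelian extension of such a field. From \cite{JLK}, Burungale and Flach \cite{BF} deduced the Birch and Swinnerton-Dyer formula for CM elliptic curves over $\Q$ of analytic rank zero. Burungale and Tian \cite{BT1} deduced Kato's conjecture for CM newforms after inverting $p$.

For forms without CM, Kato proved one divisibility. The work on the other one, from Skinner and Urban \cite{SU} to Castella, Liu and Wan \cite{CLW}, requires $p$ to be odd. So does the transfer of main conjectures along congruences \cite{GV,EPW,KLP,Na}, which moreover needs the vanishing of a $\mu$-invariant. The closest results at $p=2$ are two recent papers on the central value. Burungale and Tian \cite{BT2} prove a rank zero $2$-converse theorem and an equality in Kato's conjecture at the augmentation ideal. They point out that $\mu=0$ is not known when the image modulo $2$ is $S_3$. The preprint \cite{OA} proves the $2$-part of the Birch and Swinnerton-Dyer formula for elliptic curves over $\Q$ of Selmer corank at most one. For negative discriminants it also uses a comparison with CM forms.

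The outline of our proof is that of \cite{GV} and \cite{Mu}: one divisibility is known, both $\mu$-invariants vanish, and it remains to compare degrees. Section 2 collects what we need about zeta elements. In section 3 we show that $z_f$ is not divisible by $\varpi$. For this we pair it with the local points given by the Tate curve, which produces modular symbols, and we prove that the symbols with $2$-power denominator cannot all be congruent. Theorem \ref{general} i) then follows from one Kolyvagin derivative. In section 4 we show that congruent newforms have congruent zeta elements, without using multiplicity one modulo $2$. Section 5 finishes the proof.

Several of these ideas have predecessors. Kim and Sun \cite{KS} approach $\mu$-invariants through the generation of homology by modular symbols with $p$-power denominators. Kurihara \cite{Ku} recovers modular symbols by pairing zeta elements with local points, and Edixhoven \cite{Ed1} relates $q$-expansions to N\'eron models in the way we do. The zeta elements are viewed as a map on the whole cohomology of a modular curve in \cite{FK} and \cite{Na}.

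We do not treat higher weights or reducible $\rb_f$. For non-solvable $\rb_f$ we obtain only Theorem \ref{general}.

\section{Zeta elements}

We use the model of $X_1(N)$ over $\Q$ that classifies elliptic curves with an embedding of $\mu_N$. In this model the cusp $\infty$ is rational. We call an abelian variety $A/\Q$ \emph{modular} if it is isogenous to a product of factors of Jacobians $J_1(N)$. Then
\[
V(A)=H^1(A_{\overline{\Q}},\cF(1))
\]
is a direct sum of representations $V_f$. For $A=J_1(N)$ the $V_f$-isotypic part corresponds to the differentials $f(q^d)\,dq/q$. If $\LL/\Q$ is abelian, then $\Res_{\LL/\Q}A_\LL$ is again modular by Faltings' theorem.

Using the basis $(e^{2\pi i/2^n})_n$ of $\Z_2(1)$ we identify $V(A)$ with $H^1(A(\CC),\cF)$. Complex conjugation on $A(\CC)$ induces the involution $-c$ of $V(A)$. The superscripts $\pm$ always refer to this involution. Thus $\gamma^\pm=\frac12(1\mp c)\gamma$, and $T^+=\ker(1+c)$ for a lattice $T$. We write $\per(\omega)$ for the class of a differential $\omega$ in $H^1(A(\CC),\CC)$. The cohomology of number fields is always taken with ramification restricted to $S$ and $\infty$. Note that $H^1(\Q(i),\bT)=\varprojlim H^1(\Q(\mu_{2^n}),T)$.

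\begin{theorem}[Kato]\label{kato}
Let $A$ be modular with good reduction outside $S$. There is a unique linear map
\[
\zeta\colon V(A)\to H^1(\Q(i),V(A)\otimes\Lambda)
\]
with the following property. Let $\gamma\in H^1(A(\CC),\Q)$ and $n\ge2$, and let $\zeta_n(\gamma)$ be the image of $\zeta(\gamma)$ in $H^1(\Q(\mu_{2^n}),V(A))$. Then $\exp^*\zeta_n(\gamma)$ lies in $H^0(A,\Omega^1)\otimes\Q(\mu_{2^n})$, and for every character $\chi$ modulo $2^n$
\begin{equation}\label{rec}
\per\Big(\sum_{b\in(\Z/2^n)^\times}\chi(b)\,\sigma_b\exp^*\zeta_n(\gamma)\Big)^{\pm}=L_S(\chi)\,\gamma^\pm,\qquad \pm=\chi(-1).
\end{equation}
Here $L_S(\chi)$ acts on the $f$-isotypic part by the value of $\sum_{(m,S)=1}a_m\chi(m)m^{-s}$ at $s=1$.
\end{theorem}

For the factor attached to a newform this is \cite[Theorem 12.5 (1)]{Ka}, multiplied by the Euler factors at the odd primes of $S$. Kato's model of $X_1(N)$ differs from ours by $w_N$, which is why the conjugate form appears in his formula. The general case follows by taking products and isogenies. Uniqueness holds because, for each $V_f$, the two eigenspaces of $\Gal(\Q(i)/\Q)$ in the target are torsion free of rank one \cite[Theorem 12.4]{Ka}, and almost all of the $L$-values are non-zero \cite{Ro}.

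Uniqueness has the following consequences.
\begin{itemize}
\item The map $\zeta$ is defined over $\Q_2$. It commutes with homomorphisms of abelian varieties, and hence by Faltings' theorem with all Galois equivariant maps $V(A)\to V(A')$. In particular it is defined on each $V_f$.
\item Adding a prime $\ell$ to $S$ multiplies $\zeta$ on $V_f$ by
\[
P_\ell=\det(1-\ell^{-1}\mathrm{Frob}_\ell\mid\bT)\in\Lambda .
\]
\item For $\gamma\in V(A)^+$ the class $\zeta(\gamma)$ is fixed by $\Gal(\Q(i)/\Q)$. It is therefore the restriction of a unique class $z(\gamma)\in H^1(G_S,V(A)\otimes\Lambda)$.
\end{itemize}
We define $z_f=z(\gamma)$, where $\gamma$ is a generator of $T_f^+$.

\subsection{The quotient of the two characteristic ideals}

Let $T$ be a stable lattice in a direct sum of representations $V_f$, and define $\bH^i(T)$ as in the introduction. Choose $a$ with $\varpi^az(T^+)\subset\bH^1(T)$, modulo $\cO$-torsion, and define the fractional ideal
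\[
\delta(T)=\varpi^{-a\rank T^+}\cdot\Char\big(\bH^1(T)/\varpi^a\Lambda z(T^+)\big)\cdot\Char(\bH^2(T))^{-1}.
\]
We put $\delta_f=\delta(T_f)$. The main conjecture says that $\delta_f=(1)$.

It is convenient to have a complex with cohomology $\bH^i(T)$. Let $R\Gamma_+(-)$ be the mapping fibre of $R\Gamma(G_S,-)\to R\Gamma(\RR,-)$. It differs from cohomology with compact support only by the local complexes at the primes in $S$. So on free coefficient modules it is perfect and commutes with change of coefficients \cite[Theorem 5.1]{Fl}. Let $C(T)$ be the Selmer complex of $\bT$ with no condition at the primes in $S$ and with the condition
\[
\tau_{\le1}R\Gamma(\RR,\bT)=[\,\bT\xrightarrow{c-1}\bT^+\,]
\]
at infinity. It sits in an exact triangle
\begin{equation}\label{triangle}
R\Gamma_+(\bT)\to C(T)\to[\,\bT\xrightarrow{c-1}\bT^+\,].
\end{equation}
By Poitou--Tate duality, $H^i(G_S,\bT)\to H^i(\RR,\bT)$ is surjective for $i=2$ and bijective for $i\ge3$. Hence $C(T)$ is perfect, and its only cohomology groups are $\bH^1(T)$ and $\bH^2(T)$.

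\begin{lemma}\label{independent}
The ideal $\delta(T)$ does not depend on $S$ or on the choice of the lattice, and it is multiplicative in direct sums. After inverting $2$, the ideal $\delta_f$ is the quotient of the even parts of the two sides of \cite[Conjecture 12.10]{Ka}.
\end{lemma}

\begin{proof}
Allowing ramification at an odd prime $\ell$ does not change $\bH^1$, and it extends $\bH^2$ by $H^2(\Q_\ell,\bT)$. By local duality the characteristic ideal of this module is generated by the Euler factor at $\ell$, which is also the factor by which $z$ changes. This gives the independence of $S$ and the comparison with Kato's modules, which are defined over $\Z[1/2]$.

Let $T'\subset T$ be stable lattices such that $B=T/T'$ is killed by $\varpi$. The ideals $\delta(T)$ and $\delta(T')$ can differ only at the prime $(\varpi)$. Put $\Lb=\Lambda/\varpi$. Tate's formula over the layers of $\Q_\infty$ gives
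\[
\sum_{i=0}^2(-1)^i\rank_{\Lb}H^i(G_S,B\otimes\Lambda)=\dim B^{c=1}-\dim B .
\]
The same sum over $\RR$ equals $\dim B^{c=1}$. So $R\Gamma_+(B\otimes\Lambda)$ has Euler characteristic $-\dim B$. By \eqref{triangle} the cone of $C(T')\to C(T)$ has Euler characteristic $-\dim T^+/T'^+$ at $(\varpi)$. This cancels the change from $z(T'^+)$ to $z(T^+)$. Multiplicativity follows by choosing a lattice that is a direct sum.
\end{proof}

We call $f$ \emph{exceptional} if $H^2(\Q_2,V_f\otimes\Lambda)\neq0$. This means that $V_f(-1)$ has non-zero coinvariants over the completion of $\Q_\infty$ at $2$. By \cite[Theorem 12.5 (3)]{Ka} such an $f$ does not have potentially good reduction at $2$. So $V_f|_{G_{\Q_2}}$ is a non-split extension of two characters. As $2$ is totally ramified in $\Q_\infty$, we obtain:
\begin{equation}\label{exc}
\parbox{0.85\textwidth}{If $f$ is exceptional and $\psi$ is a Dirichlet character of odd conductor with $\psi(2)\ne1$, then $f\otimes\psi$ is not exceptional.}
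\end{equation}
We will use the following two results.

\begin{theorem}\label{known}\leavevmode
\begin{itemize}
\item[i)] \cite[Theorem 12.5 (3)]{Ka} If $f$ is not exceptional, then $\delta_f\subset\Lambda[1/2]$.
\item[ii)] \cite[Theorem 2.6]{BT1} If $f$ has CM, then $\delta_f\Lambda[1/2]=\Lambda[1/2]$.
\end{itemize}
\end{theorem}

\subsection{Integrality}

From now on $\rb=\rb_f$ is irreducible. All stable lattices in $V_f$ are then homothetic. Let $N\geq5$ be an integer whose prime factors lie in $S$. The Hecke operators outside $S$ cut out a direct summand $H(N)$ of $H^1(X_1(N)_{\overline{\Q}},\cO(1))$ that accounts exactly for the composition factors isomorphic to $\rb$. It is also a direct summand of the cohomology of the open curve $Y_1(N)$.

\begin{lemma}\label{integral}
Let $\LL$ be a real abelian field, unramified outside $S$, with $\LL\cap\Q_\infty=\Q$ and Galois group $\Delta$. Let $H$ be $H(N)$ or $T_f$, and let $H[\Delta]$ be the module induced from $\LL$. Then $H^1(\Q(i),H[\Delta]\otimes\Lambda)$ is free over $\Lambda$ and contains $\zeta(H[\Delta])$. Moreover $z(H[\Delta]^+)\subset\bH^1(H[\Delta])$.
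\end{lemma}

\begin{proof}
The composition factors of $H[\Delta]/\varpi$ are twists of $\rb$, so this module has no invariants over $\Q(i)$. Hence $X,\varpi$ is a regular sequence on $H^1(\Q(i),H[\Delta]\otimes\Lambda)$, which is therefore free. Also, restriction identifies $\bH^1(H[\Delta])$ with its invariants under $\Gal(\Q(i)/\Q)$, so the last claim follows from the second. As $T_f$ is a quotient of some $H(N)$, we may assume $H=H(N)$.

Let $m$ be the conductor of $\LL$. Choose an integer $b>1$ with $b\equiv1$ modulo $12Nm\prod_{\ell\in S}\ell$. The group $H^1(Y_1(N)(\CC),\Z)$ is generated by the Poincar\'e duals $\gamma_\xi$ of the Manin symbols, $\xi\in\mathrm{SL}_2(\Z)$. For each $\xi$, Kato constructs norm compatible classes over the fields $\Q(\mu_{m2^n})$ with coefficients in $H^1(Y_1(N)_{\overline{\Q}},\Z_2(1))$ \cite[\S8]{Ka}. We take both of his auxiliary integers equal to $b$. By \cite[Theorems 5.6 and 9.7]{Ka} these classes satisfy \eqref{rec} for $\gamma_\xi$ and all $\chi$ modulo $m2^n$, with the additional factor $(b^2-b\chi(b))^2$ on the right.

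Corestrict these classes to $\LL(\mu_{2^n})$ and project them to the cuspidal part. Under Shapiro's lemma the resulting formulas are \eqref{rec} for $\Res_{\LL/\Q}J_1(N)$ and $\gamma_\xi\otimes1$, with the same additional factor. The projections of the $\gamma_\xi$ generate $H(N)$, and $\zeta$ commutes with $\Delta$. By uniqueness, $(b^2-b\sigma_b^{-1})^2\zeta(\gamma)$ is integral for every $\gamma\in H[\Delta]$. So is $\varpi^a\zeta(\gamma)$ for some $a$. The two multipliers are coprime in $\Lambda$ and the module is free, so $\zeta(\gamma)$ is integral.
\end{proof}

In particular $z_f\in\bH^1(T_f)$. The first argument of the proof also shows that $\bH^1(T_f)$ is free of rank one.

\section{Modular symbols and Euler systems}

In this section we prove Theorem \ref{general} i).

\subsection{Indivisibility of the zeta element}

\begin{lemma}\label{symbols}
Let $\varepsilon\colon\Gamma_0(N)\to\cO^\times$ be a character, and let $\Phi\colon\mathbb{P}^1(\Q)\to\cF$ satisfy
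\[
\Phi(gx)-\Phi(gy)=\varepsilon(g)(\Phi(x)-\Phi(y))\qquad\text{for all }g\in\Gamma_0(N).
\]
If $\Phi$ is constant modulo $\varpi\cO$ on $\Z[1/2]$, then $\Phi(g0)-\Phi(0)\in\varpi\cO$ for all $g\in\Gamma_1(N)$.
\end{lemma}

\begin{proof}
Call two points of $\mathbb{P}^1(\Q)$ \emph{neighbours} if they are distinct modulo every odd prime. This relation is preserved by $\mathrm{GL}_2(\Z[1/2])$, and the set of neighbours of $\infty$ is $\Z[1/2]$. So $\Phi$ is constant modulo $\varpi\cO$ on the neighbours of any point of $\Gamma_0(N)\infty$, that is, of any point whose denominator is divisible by $N$.

Let $g\in\Gamma_1(N)$ and $s=g\infty$. If $s=\infty$, then $g0\in\Z$ and we are done. Otherwise let $N_0$ be the odd part of $N$. By a theorem of Vaserstein \cite{Va,Li}, the matrices
\[
\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad\begin{pmatrix}1&0\\N_0x&1\end{pmatrix}\qquad(x\in\Z[1/2])
\]
generate the group of all elements of $\mathrm{SL}_2(\Z[1/2])$ that are upper triangular unipotent modulo $N_0$. Write $g$ as a product of such matrices, with partial products $1=g_0,g_1,\dots,g_r=g$. The points $w_j=g_j\infty$ have denominators divisible by $N_0$. For each $j$ we have $w_{j+1}=w_j$ or $g_{j+1}0=g_j0$. In both cases $g_j0$ is a common neighbour of $w_j$ and $w_{j+1}$.

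Now consider $h(x)=s+2^e(x-s)$, where $e>0$ is such that $(2^e-1)s\in\Z[1/2]$. This is an upper triangular element of $\mathrm{GL}_2(\Z[1/2])$ that fixes $\infty$ and $s$. If $e$ is large, then $hw_j$ is $2$-adically close to $s$ for every $w_j\neq\infty$. As $N$ divides the denominator of $s$, it then divides the denominators of all the points
\[
\infty=hw_0,\ hw_1,\ \dots,\ hw_r=s .
\]
Consecutive points still have a common neighbour. So $\Phi$ takes a single value modulo $\varpi\cO$ on the neighbours of all these points. Both $0$ and $g0$ are among these neighbours.
\end{proof}

\begin{proposition}\label{primitive}
The element $z_f$ is not divisible by $\varpi$ in $\bH^1(T_f)$. Hence $\bH^1(T_f)/\Lambda z_f$ is finitely generated over $\cO$.
\end{proposition}

\begin{proof}
Let $\omega=\sum_{(m,S)=1}a_mq^m\,dq/q$. This is a differential on $X_1(N)$ for some $N$ with prime factors in $S$. It is obtained from $f$ by a linear combination of degeneracy maps, and the same combination embeds $V_f$ into $V(J_1(N))$. We take $T=V_f\cap H(N)$.

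Choose a generator $\gamma$ of $T^+$ with algebraic coefficients. Then $\gamma=\Omega^{-1}\per(\omega)^+$ for some $\Omega\in\CC^\times$. Put
\[
\Phi(x)=\frac1{2\Omega}\Big(\int_\infty^x\omega+\int_\infty^{-x}\omega\Big).
\]
By the Manin--Drinfeld theorem $\Phi$ takes values in $\cF$, and it transforms as in Lemma \ref{symbols}. The numbers $\Phi(g0)-\Phi(0)$ with $g\in\Gamma_1(N)$ are the values of $\gamma$ on $H_1(X_1(N)(\CC),\Z)$. Since $T^+$ is saturated in $H^1(X_1(N)(\CC),\cO)$, one of them is a unit.

Write $\exp^*\zeta_n(\gamma)=y_n\omega$ with $y_n\in\overline{\Q}\otimes\Q(\mu_{2^n})$. By \eqref{rec}, the sum $\sum_b\chi(b)\sigma_by_n$ equals $\Omega^{-1}L_S(f,\chi,1)$ for even $\chi$ and is zero for odd $\chi$. Let $\eta=e^{2\pi i/2^n}$ and $a\in\Z$. Expanding the function $m\mapsto\eta^{am}$ on $(\Z/2^n)^\times$ in characters gives
\begin{equation}\label{birch}
\Tr(\eta^ay_n)=\frac1\Omega\sum_{(m,S)=1}\frac{\eta^{am}+\eta^{-am}}2\,\frac{a_m}{m^s}\Big|_{s=1}=\Phi(a/2^n),
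\end{equation}
where $\Tr$ is the trace from $\Q(\mu_{2^n})$ to $\Q$.

Assume now that $\varpi$ divides $z_f$. Then it divides $\zeta_n(\gamma)$ for all $n$. Let $\m$ be the maximal ideal of $\Z_2[\mu_{2^n}]$. The Tate curve gives a point of $X_1(N)$ over $\Z_2[[q]]$ that lies in the smooth locus and specializes to $\infty$ at $q=0$. By the N\'eron mapping property, its difference with $\infty$ is a point of the formal group of the N\'eron model of $J_1(N)$. Putting $q=t\in\m$ we get a point $Q_t\in J_1(N)(\Q_2(\mu_{2^n}))$ with
\[
\log_\omega Q_t=\sum_{(m,S)=1}\frac{a_m}mt^m .
\]
Only odd $m$ occur, so this series lies in $t+t^2\cO[[t]]$. Therefore its values span $\cO\otimes_{\Z_2}\m$ over $\cO$.

The local Tate pairing of $\zeta_n(\gamma)$ with the Kummer class of $Q_t$ is $\pm\Tr(y_n\log_\omega Q_t)$ \cite[II, Theorem 1.4.1]{Ka2}. By assumption it lies in $\varpi\cO$. So $\Tr(y_n\m)\subset\varpi\cO$. Taking the elements $\eta^a-1\in\m$ and using \eqref{birch}, we see that $\Phi$ is constant modulo $\varpi\cO$ on $\Z[1/2]$. By Lemma \ref{symbols} all values of $\gamma$ lie in $\varpi\cO$, a contradiction.
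\end{proof}

\subsection{Derivative classes and Tchebotarev's Theorem}

Assume from now on that $\rb$ is not induced from $\Q(\sqrt2)$. By Dickson's classification the projective image of $\rb$ is either dihedral of order twice an odd number, or a simple group $\mathrm{SL}_2(\FF_{2^r})$. In both cases $\rb(G_{\Q_\infty})$ has even order. We fix $\tau\in G_{\Q_\infty}$ such that $\rb(\tau)$ has order $2$.

Let $T=T_f$ and put
\[
M=\bT/\varpi,\qquad \Lb_n=k[X]/X^n,\qquad M_n=M/X^n .
\]
We fix a cocycle $z$ that represents $z_f=z(\gamma)$.

\begin{lemma}\label{kappa}
Let $\ell\notin S$ be a prime with a Frobenius element $\varphi$ that acts on $M_n$ as $\tau$. Let $\theta$ be an element of the corresponding inertia group that is non-trivial on $\Q(\sqrt\ell)$. Then there is a cocycle $\kappa\colon G_{S\cup\{\ell\}}\to M_n$ such that
\begin{itemize}
\item[i)] its class at infinity lies in the image of $H^1(\RR,\bT)$,
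\item[ii)] $\kappa(\theta)=(\tau-1)z(\varphi)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Delta=\Gal(\Q(\sqrt\ell)/\Q)=\{1,s\}$, and let $\aug\colon\bT[\Delta]\to\bT$ be the augmentation. Apply Lemma \ref{integral} with the set $S\cup\{\ell\}$. The class $z(\gamma\otimes1)$ is integral and its augmentation is $P_\ell z_f$. So we can represent it by a cocycle $x$ with $\aug(x)=P_\ell z$.

As $\ell$ is odd, $P_\ell$ reduces to $\det(\varphi-1\mid M)$ modulo $\varpi$. Its image in $\Lb_n$ is $\det(\tau-1)=0$. Hence the reduction of $x$ takes values in $(1+s)M_n$, and we write it as $(1+s)\kappa$. Complex conjugation is trivial in $\Delta$. So the coefficient of $1$ in $x$ is a cocycle on $G_\RR$ with values in $\bT$, and it lifts $\kappa$. This proves i).

Let $I$ be the inertia group. The image of $\varphi$ in $\Gamma$ has infinite order, so $\varphi$ has no invariants on $H^1(I,\bT[\Delta])=H^1(I,T[\Delta])\otimes\Lambda$. Thus there is $v\in\bT[\Delta]$ with $x(g)=(g-1)v$ for all $g\in I$. Taking $g=\theta$ shows that $\kappa(\theta)$ is the image of $\aug(v)$ in $M_n$.

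The element $x(\varphi)-(\varphi-1)v$ is fixed by $I$. So it lies in $(1+s)\bT$, and its augmentation is divisible by $2$. We obtain
\[
\det(\varphi-1\mid M)\,z(\varphi)=(\varphi-1)\aug(v)\qquad\text{in }M .
\]
Since $\varphi-1$ is injective on $M$, we have $\aug(v)=\mathrm{adj}(\varphi-1)z(\varphi)$ in $M$. On $M_n$ this adjugate is $\mathrm{adj}(\tau-1)=\tau-1$, which proves ii).
\end{proof}

\begin{proposition}\label{mu}
The module $\bH^2(T_f)$ is finitely generated over $\cO$.
\end{proposition}

\begin{proof}
Let $M_n^*=\Hom(M_n,\mu_2)$, which we identify with $\Hom_{\Lb_n}(M_n,\Lb_n)$, and let $M^*=\bigcup_n M_n^*$. Let $Y\subset H^1(G_S,M^*)$ consist of the classes that are trivial at all primes in $S$ and orthogonal to the image of $H^1(\RR,\bT)$ at infinity.

It suffices to show that $Y$ is finite. Indeed, the modules $H^2(\Q_\ell,\bT)$ for $\ell\in S$ are finitely generated over $\cO$. The kernel of the map from $\bH^2(T)$ to their sum is dual to the group of everywhere locally trivial classes in $H^1(G_S,\Hom(\bT,\mu_{2^\infty}))$. A subgroup of finite index of the $\varpi$-torsion of this group comes from $Y$. As the dual of $Y$ is finitely generated over $\Lb$, we only have to find a power of $X$ that kills $Y$.

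Let $\MM=\Q(\rb)\Q_\infty$. For some $j$ the group $\Gal(\MM/\Q)$ has a central element acting on $M$ by $(1+X)^{2^j}$. By Sah's lemma, $X^{2^j}$ kills $H^1(\MM/\Q,M)$ and $H^1(\MM/\Q,M^*)$.

The module $H^1(G_S,M)$ is torsion free over $\Lb$, and $z$ is non-zero in it by Proposition \ref{primitive}. So $z(G_\MM)$ spans a non-zero Galois stable submodule of $M$. As $\rb$ is irreducible, this submodule is not contained in $(\tau-1)M$. Hence $z$ induces a non-zero homomorphism
\[
u\colon G_\MM\to M/(\tau-1)M\cong\Lb .
\]
Its image is stable under $(1+X)^{2^j}$ and is therefore infinite. Fix $d$ such that the image of $u$ modulo $X^{d+1}$ has at least four elements.

Let $y\in Y$. For large $n$ it comes from a cocycle with values in $M_n^*$ that satisfies the same local conditions, and we denote this cocycle by $y$ as well. It induces a homomorphism
\[
w\colon G_\MM\to M_n^*/(\tau-1)M_n^*\cong\Lb_n .
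\]
Let $g\in G_\MM$. By Tchebotarev's Theorem there is a prime $\ell\notin S$ with a Frobenius element $\varphi$ that agrees with $\tau g$ on a finite Galois extension through which $M_n$, $y$ and the reduction of $z$ factor. Let $\kappa$ be given by Lemma \ref{kappa}. The local pairings of $\kappa$ with the multiples of $y$ vanish at all places other than $\ell$. By global reciprocity they vanish at $\ell$. As $y$ is unramified at $\ell$, this means
\[
\langle(\tau-1)z(\tau g),\,y(\tau g)\rangle=\langle\kappa(\theta),y(\varphi)\rangle=0\qquad\text{in }\Lb_n .
\]
The form $\langle(\tau-1)\,\cdot\,,\cdot\,\rangle$ induces a perfect pairing between the $\tau$-coinvariants of $M_n$ and of $M_n^*$. Writing $u_0$ and $w_0$ for the images of $z(\tau)$ and $y(\tau)$, we get
\[
(u_0+u(g))(w_0+w(g))=0\qquad\text{for all }g\in G_\MM .
\]
By the choice of $d$, the first factor is non-zero modulo $X^{d+1}$ on a subset of $G_\MM$ of measure at least $3/4$. On this subset $X^dw$ is constant. The fibres of a non-zero homomorphism have measure at most $1/2$, so $X^dw=0$.

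Thus $X^dy(G_\MM)$ spans a Galois stable submodule of $(\tau-1)M_n^*$. Every non-zero Galois stable submodule of $M_n^*$ contains the irreducible module $X^{n-1}M_n^*$, which is not contained in $(\tau-1)M_n^*$. So $X^dy$ vanishes on $G_\MM$, and $X^{d+2^j}$ kills $Y$.
\end{proof}

Propositions \ref{primitive} and \ref{mu} prove Theorem \ref{general} i).

\section{Congruences between zeta elements}

We assume that $S$ contains an odd prime. Let $\mathcal N$ be the set of newforms $g$ with $\rb_g\cong\rb$ whose level is divisible only by primes in $S$. By Lemma \ref{integral} we can reduce $\zeta$ on $T_g$ to a map
\[
\zb_g\colon\rb\to H^1(\Q(i),\rb\otimes\Lambda).
\]
It does not depend on the isomorphism $\rb_g\cong\rb$, because the automorphisms of $\rb$ are scalars. We want to compare these maps.

Fix $f\in\mathcal N$. For a modular abelian variety $A$, let $e$ be the projection of $V(A)$ onto the sum of the $V_g$-isotypic parts with $g\in\mathcal N$ and $\zb_g=\zb_f$. It commutes with all homomorphisms of abelian varieties.

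\begin{lemma}\label{idempotent}
Let $N\ge5$ be divisible only by primes in $S$. Then $e$ preserves $H(N)$, and it is induced by an element of $\End(J_1(N))\otimes\cO$.
\end{lemma}

\begin{proof}
Put $H=H(N)$, and let $\cA$ be the commutant of $\End_{\cO[G_S]}(H)$ in $\End_\cO(H)$. This is a saturated subalgebra that contains the image of $G_S$, and $\cA[1/2]=\prod_g\End(V_g)$.

Let $G_S$ act on $\End_\cO(H)$ by left multiplication. By Lemma \ref{integral} we can view $\zeta$ as an element of $H^1(\Q(i),\End_\cO(H)\otimes\Lambda)$. As $\zeta$ commutes with $\End_{\cO[G_S]}(H)$, it comes from $\cA$ after inverting $2$. Now $H^1(\Q(i),B\otimes\Lambda)$ has no $\varpi$-torsion for any lattice $B$, because $(B/\varpi)\otimes\Lambda$ has no invariants. Applying this to $B=\End_\cO(H)/\cA$ gives
\[
\zeta\in H^1(\Q(i),\cA\otimes\Lambda).
\]

The image of $\cO[G_S]$ in $\cA$ has $\rb$ as its only simple module, so its quotient by the radical is $M_2(k)$. Lifting matrix units, we can write $\cA=M_2(R)$ for an order $R\subset\prod_g\cF$. Each $g$ gives a map $R\to\cO$, and the induced map $\cA\to M_2(\cO)=\End(T_g)$ sends $\zeta$ to the zeta map of $T_g$. Hence $\zb_g$ depends only on the maximal ideal of $R$ determined by $g$. Since $R$ is a product of local rings, it follows that $e\in R$.

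So $e$ preserves $H^1(X_1(N)_{\overline{\Q}},\cO(1))$, and the last claim follows from Faltings' theorem.
\end{proof}

\begin{proposition}\label{congruence}\leavevmode
\begin{itemize}
\item[i)] For every $f\in\mathcal N$ there is $f'\in\mathcal N$, of level not divisible by $4$, with $\zb_{f'}=\zb_f$.
\item[ii)] If the levels of $f,g\in\mathcal N$ are not divisible by $4$ and $a_2(f)\equiv a_2(g)\bmod\varpi$, then $\zb_f=\zb_g$.
\end{itemize}
\end{proposition}

\begin{proof}
i) Let $2^rN_0$ be a multiple of the level of $f$, where $r\ge1$ and $N_0\geq5$ is odd with prime factors in $S$. For $j\ge2$ both inclusions
\[
\Gamma_1(2^jN_0)\subset\Gamma_1(2^{j-1}N_0)\cap\Gamma_0(2^j)\subset\Gamma_1(2^{j-1}N_0)
\]
have index $2$. So $Y_1(2^rN_0)\to Y_1(2N_0)$ is a composition of \'etale double covers defined over $\Q$.

Let $Y'\to Y$ be one of them, with involution $\sigma$, and let $H'$ and $H$ be the $\rb$-parts of the cohomology of the two curves. The kernel and cokernel of
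\[
H^1(Y_{\overline{\Q}},k)\to H^1(Y'_{\overline{\Q}},k)^\sigma
\]
are subquotients of the groups $H^i(\langle\sigma\rangle,k)$, on which the Galois group acts trivially. Hence $H/\varpi=(H'/\varpi)^\sigma$. In particular $H$ is saturated in $H'$, so $e$ preserves $H$ if it preserves $H'$. If $eH'\ne0$, then the involution $\sigma$ has a non-zero fixed vector in $eH'/\varpi$, and so $eH\neq0$. Starting from Lemma \ref{idempotent} and descending, we find $eH(2N_0)\ne0$. This is the claim.

ii) Assume that $\zb_f\neq\zb_g$. Let $\omega_f$ and $\omega_g$ be the differentials obtained from $f$ and $g$ by deleting all coefficients whose index is divisible by an odd prime of $S$. They are defined on $X_1(2N_0)$ for a suitable odd $N_0\ge5$ with prime factors in $S$. We have $e\omega_f=\omega_f$ and $e\omega_g=0$. Since $a_{2^j}\equiv a_2^j\bmod\varpi$ for both forms, the $q$-expansions of $\omega_f$ and $\omega_g$ are congruent modulo $\varpi$.

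By \cite{DR} the curve $X_1(2N_0)$ has a semistable model over $\Z_2$ whose special fibre consists of two copies $Z_\infty$ and $Z_0$ of $X_1(N_0)_{\FF_2}$, where $\infty\in Z_\infty$. The degeneracy map $\pi\colon X_1(2N_0)\to X_1(N_0)$ given by $q\mapsto q^2$ is inseparable on $Z_\infty$ and an isomorphism on $Z_0$. Let $\cL$ be the module of sections of the dualizing sheaf over $\cO$. It is the cotangent space of the N\'eron model of $J_1(2N_0)$, so $e\cL\subset\cL$ by Lemma \ref{idempotent}.

Both $\omega_f$ and $\omega_g$ lie in $\cL$. For a form of odd level this is clear. For a form of even level, the differential has an integral $q$-expansion and is an eigenvector of $w_2=-U_2$ with unit eigenvalue. So it is integral along both components.

The reduction of $\omega_f-\omega_g$ vanishes on $Z_\infty$. Therefore it has no residues at the double points and is a holomorphic differential on $Z_0$. Lift this to a differential $\omega'$ on $X_1(N_0)_\cO$. Then $\omega_f-\omega_g\in\pi^*\omega'+\varpi\cL$, and applying $e$ gives
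\[
\omega_f\in\pi^*(e\omega')+\varpi\cL .
\]
The differential $e\omega'$ is integral by Lemma \ref{idempotent}, so the $q$-expansion of $\pi^*(e\omega')$ is divisible by $2$. This contradicts $a_1(f)=1$.
\end{proof}

\begin{corollary}\label{same}\leavevmode
\begin{itemize}
\item[i)] If $\rb|_{G_{\Q_2}}$ is not a sum of two distinct unramified characters, then all $\zb_g$ with $g\in\mathcal N$ are equal.
\item[ii)] The same holds if $\mathcal N$ contains the newform of an elliptic curve over $\Q$.
\item[iii)] If $\rb$ is induced from an imaginary quadratic field and $S$ is large enough, then for every $f\in\mathcal N$ there is a CM form $g\in\mathcal N$ with $\zb_g=\zb_f$.
\end{itemize}
\end{corollary}

\begin{proof}
Let $g\in\mathcal N$ have level not divisible by $4$. If $a_2(g)\equiv0$, then $\rb|_{G_{\Q_2}}$ is irreducible. Otherwise it has an unramified quotient on which Frobenius acts by $a_2(g)$. For odd level this is \cite[Theorems 2.5 and 2.6]{Ed2}, and for even level $g$ is an unramified twist of the Steinberg representation at $2$. So there is only one possible value of $a_2(g)$ modulo $\varpi$, unless $\rb$ is unramified at $2$ with distinct Frobenius eigenvalues $\alpha$ and $\beta$. In that case the possible values are $\alpha$ and $\beta$. Together with Proposition \ref{congruence} this proves i).

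In ii) we may assume that we are in the second case. Then $\alpha$ and $\beta$ are the two elements of $\FF_4\setminus\FF_2$. Let $f$ be the newform of the elliptic curve and choose $f'$ as in Proposition \ref{congruence} i). Let $\sigma\in G_{\Q_2}$ be a Frobenius element, acting on coefficients. The map $\zb_f$ is defined over $\FF_2$, so the conjugate form $\sigma f'$ satisfies $\zb_{\sigma f'}=\sigma\zb_{f'}=\zb_f$. The forms $f'$ and $\sigma f'$ realize both values $\alpha$ and $\beta$, and ii) follows.

For iii) write $\rb=\mathrm{Ind}_\KK^\Q\chi$. Choose a Hecke character $\psi_0$ of $\KK$ of infinity type $(1,0)$ and odd conductor, and let $\chi_0$ be the reduction of the associated $2$-adic character. Let $\psi$ be the product of $\psi_0$ and the Teichm\"uller lift of $\chi\chi_0^{-1}$. The theta series $g_1$ of $\psi$ is a CM newform with $\rb_{g_1}\cong\rb$. Replacing $\chi$ by its conjugate under $\Gal(\KK/\Q)$ gives a second form $g_2$. We take $S$ so large that $g_1,g_2\in\mathcal N$.

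In the situation of i) we are done. Otherwise $2=\p\overline{\p}$ splits in $\KK$, because at an inert prime Frobenius has trace zero and hence equal eigenvalues. Characters of odd order are then unramified at $\p$ and $\overline{\p}$, so $g_1$ and $g_2$ have odd level. Exactly one of $\psi(\p)$ and $\psi(\overline{\p})$ is a unit, say the second. Then $a_2(g_1)\equiv\chi(\overline{\p})$ and $a_2(g_2)\equiv\chi(\p)$. These are the two values $\alpha$ and $\beta$.
\end{proof}

\section{Degrees and the main conjecture}

\subsection{Comparing the invariants}

By Theorem \ref{general} i) the ideal $\delta_f$ is generated by a quotient of two distinguished polynomials. Its degree is
\[
\nu(f)=\rank_\cO\big(\bH^1(T_f)/\Lambda z_f\big)-\rank_\cO\bH^2(T_f).
\]
Let $D_f\subset\rb$ be the line $T_f^+/\varpi$. It is fixed by $c$. So if $\rb(c)\ne1$, then $D_f$ is the same for all $f\in\mathcal N$.

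\begin{lemma}\label{degree}
If $f,g\in\mathcal N$ satisfy $\zb_f=\zb_g$ and $D_f=D_g$, then $\nu(f)=\nu(g)$.
\end{lemma}

\begin{proof}
Let $\cK_f$ be the cone of the map $\Lambda[-1]\to C(T_f)$ given by $z_f$. Its cohomology groups are $\bH^1(T_f)/\Lambda z_f$ and $\bH^2(T_f)$, which are finitely generated over $\cO$. So $-\nu(f)$ is the Euler characteristic of $\cK_f\otimes^{\mathbf L}_\cO k$.

The complex $C(T_f)\otimes^{\mathbf L}_\cO k$ is the Selmer complex of $M=\rb\otimes\Lambda$ with the condition $[M\xrightarrow{c-1}D_f\otimes\Lambda]$ at infinity. It depends only on $\rb$ and $D_f$. The map from this local condition to $R\Gamma(\RR,M)$ is bijective on $H^0$ and injective on $H^1$. Hence the first cohomology group of the Selmer complex injects into $H^1(G_S,M)$, and so into $H^1(\Q(i),M)$. There the reduction of $z_f$ is the value of $\zb_f$ on a generator of $D_f$. Thus $\cK_f\otimes^{\mathbf L}k\cong\cK_g\otimes^{\mathbf L}k$.
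\end{proof}

For exceptional $f$, Kato's divisibility allows $\delta_f$ to have a pole. We exclude it by twisting.

\begin{lemma}\label{unit}
Assume that $\nu(f\otimes\psi)=0$ for every even Dirichlet character $\psi$ of $2$-power order. Then $\delta_f=(1)$.
\end{lemma}

\begin{proof}
If $f\otimes\psi$ is not exceptional, then $\delta_{f\otimes\psi}$ is generated by a distinguished polynomial by Theorem \ref{known} i). Its degree is zero, so $\delta_{f\otimes\psi}=(1)$. We may therefore assume that $f$ is exceptional.

Let $n\ge1$, and add to $S$ a prime $\ell$ dividing $2^{2^n}+1$. Let $\LL$ be the maximal real $2$-extension of $\Q$ in $\Q(\mu_\ell)$ and $\Delta=\Gal(\LL/\Q)$. The decomposition group $\Delta_2$ at $2$ has order $2^n$. Let $\gamma$ generate $T_f^+$. By Lemma \ref{integral} the class $z(\gamma\otimes1)$ gives a map
\[
\Lambda[\Delta][-1]\to C(T_f[\Delta]).
\]
Its cone $\cK$ is perfect over $\Lambda[\Delta]$ by \eqref{triangle}. The reduction of $\cK$ modulo the maximal ideal of $\cO[\Delta]$ is $\cK_f\otimes^{\mathbf L}k$, which has finite cohomology. By the topological Nakayama lemma, $\cK$ is perfect over $\cO[\Delta]$.

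For $j\ge0$ let $t_j\in\cO[\Delta]$ be minus the trace of $X^j$ on $\cK$. For a character $\psi$ of $\Delta$ the corresponding specialization of $\cK$ is $\cK_{f\otimes\psi}$. So $\psi(t_j)$ is the sum of the $j$-th powers of the zeros of $\delta_{f\otimes\psi}$ minus the same sum for the poles. By \eqref{exc} and the first paragraph, $\psi(t_j)=0$ whenever $\psi$ is non-trivial on $\Delta_2$. Hence $t_j$ is invariant under $\Delta_2$, and its augmentation is divisible by $2^n$.

This augmentation depends only on $\delta_f$ and $j$. As $n$ is arbitrary, it vanishes for all $j$. So the zeros and poles of $\delta_f$ cancel.
\end{proof}

\subsection{The value at the trivial character}

\begin{proposition}\label{descent}
Let $A$ be a modular abelian variety whose $2^\infty$-Selmer group over $\Q$ is finite, and let $T=H^1(A_{\overline{\Q}},\Z_2(1))$. Then a generator of $\delta(T)$ is regular at $X=0$, and up to a $2$-adic unit its value there is
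\[
\frac{L(A,1)}{\Omega_A}\cdot\frac{|A(\Q)|\,|A^t(\Q)|}{|\Sha(A)[2^\infty]|\,\prod_\ell c_\ell}.
\]
Here $\Omega_A$ is the N\'eron volume of $A(\RR)$ and the $c_\ell$ are the Tamagawa numbers.
\end{proposition}

\begin{proof}
Let $C_0=C(T)\otimes^{\mathbf L}_\Lambda\Z_2$, and let $\omega_A$ be a N\'eron differential of top degree $d=\dim A$. The Kummer conditions at the primes in $S$ give an exact triangle
\[
R\Gamma_f(\Q,T)\to C_0\to\bigoplus_{\ell\in S}R\Gamma_{/f}(\Q_\ell,T).
\]
The Kummer image at infinity is all of $H^1(\RR,T)$. So by Poitou--Tate duality the cohomology groups of the first term, in degrees $1$, $2$ and $3$, are the $2$-parts of $A^t(\Q)$, of the dual of $\Sha(A)$ and of the dual of $A(\Q)$. The determinants of the local terms are computed in the proof of \cite[Proposition 2.1]{BF}. It follows as there that $\exp^*$ identifies $C_0\otimes\Q_2$ with $H^0(A,\Omega^1)\otimes\Q_2$ in degree one, and that it maps $\det^{-1}C_0$ to
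\[
\frac{|\Sha(A)[2^\infty]|\,\prod_\ell c_\ell}{|A(\Q)|\,|A^t(\Q)|}\prod_{\ell\in S}L_\ell(A,1)^{-1}\cdot\Z_2\,\omega_A .
\]
In particular $\bH^2(T)$ is not supported at $X=0$.

Let $\gamma_1,\dots,\gamma_d$ be a basis of $H^1(A(\CC),\Z)^+$, and let $\omega_i$ be the dual exponential of the image of $z(\gamma_i)$ in $H^1(\Q,V(A))$. The value we are looking for is the quotient of $\omega_1\wedge\dots\wedge\omega_d$ by a generator of the lattice above. Formula \eqref{rec} for the trivial character modulo $4$ gives $\per(\omega_i)^+=\frac12L_S(1)\gamma_i$.

Let $r$ be the number of free summands of $H_1(A(\CC),\Z)$ as a module over $\Z[\Gal(\CC/\RR)]$. The pairing between the conjugation invariant parts of $H^1(A(\CC),\Z)$ and $H_1(A(\CC),\Z)$ has determinant $\pm2^r$, and $A(\RR)$ has $2^{d-r}$ components. Hence
\[
\omega_1\wedge\dots\wedge\omega_d=\pm\frac{2^{-d}L_S(A,1)\cdot2^r}{2^{r-d}\,\Omega_A}\,\omega_A=\pm\frac{L_S(A,1)}{\Omega_A}\,\omega_A .
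\]
As $L_S(A,1)=L(A,1)\prod_{\ell\in S}L_\ell(A,1)^{-1}$, this gives the claim.
\end{proof}

\subsection{Proofs of the main results}

By Lemma \ref{independent} we may enlarge $S$ whenever we compare two forms.

\begin{proof}[Proof of Theorem \ref{general} ii)]
We have $\nu(f)=0$. By Corollary \ref{same} i) and Lemma \ref{degree}, $\nu(g)=0$ for every newform $g$ with $\rb_g\cong\rb_f$. This set of forms is stable under twisting by characters of $2$-power order, so Lemma \ref{unit} applies to each of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} a)]
The projective image of $\rb$ has only one subgroup of index $2$. So $\rb$ is not induced from $\Q(\sqrt2)$, and $\rb(c)\neq1$. By Theorem \ref{known} ii), $\nu$ vanishes on the CM forms with residual representation $\rb$. By Corollary \ref{same} iii) and Lemma \ref{degree}, it vanishes on all newforms with residual representation $\rb$. Now apply Lemma \ref{unit}. Both sides are prime to $2$ by Theorem \ref{general} i).
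\end{proof}

For part b) we use the following case of \cite[Theorem 1.1]{OA}: the $2$-part of the Birch and Swinnerton-Dyer formula holds for every elliptic curve over $\Q$ with finite $2^\infty$-Selmer group.

\begin{proof}[Proof of Theorem \ref{main} b)]
By part a) we may assume that the discriminant of $E$ is positive. Replacing $E$ by its twist by $-1$ if necessary, we only have to treat the forms $f_E\otimes\psi$ with $\psi$ even.

Write $E$ as $y^2=h(x)$, where $h\in\Z[x]$ is monic with roots $e_1>e_2>e_3$. The line $D_{f_E}\subset E[2]$ is generated by half of the purely imaginary period, which is the point $(e_3,0)$. Choose an odd prime $\ell$ that does not divide the discriminant of $h$, and an integer $t>e_1$, such that $\ell\mid h(t)$. Consider
\[
E_t\colon\ y^2=\prod_{i=1}^3\Big(x-\frac1{t-e_i}\Big).
\]
This curve is defined over $\Q$. The map $e_i\mapsto1/(t-e_i)$ is Galois equivariant and preserves the order of the roots. So it gives an isomorphism $E[2]\cong E_t[2]$ that respects the lines $D$. The same is true for every twist of $E_t$ by a positive integer.

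At a prime above $\ell$ exactly one root of the new cubic is not integral, and the other two are incongruent units. So $E_t$ has potentially multiplicative reduction at $\ell$. We consider twists by positive integers with prescribed behaviour at $2$ and at all bad primes. At $2$ we choose it such that the twist is not exceptional, which is possible by \eqref{exc}. At $\ell$ we can choose split or non-split multiplicative reduction. These two choices give opposite root numbers, and we take the one with root number $+1$. By \cite[Theorem B]{FH} one of these twists, say $E'$, satisfies $L(E',1)\neq0$.

The Selmer group of $E'$ is finite by \cite[Corollary 14.3]{Ka}. By \cite{OA} and Proposition \ref{descent}, the generator of $\delta_{f_{E'}}$ takes a unit value at $X=0$. As $f_{E'}$ is not exceptional, this generator is a distinguished polynomial. So $\nu(f_{E'})=0$.

For even $\psi$ of $2$-power order, the form $f_E\otimes\psi$ has the same residual representation and the same line $D$ as $f_{E'}$. By Corollary \ref{same} ii) and Lemma \ref{degree} we get $\nu(f_E\otimes\psi)=0$ for all such $\psi$. Lemma \ref{unit} and Theorem \ref{general} i) finish the proof.
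\end{proof}

\begin{proof}[Proof of Corollary \ref{bsd}]
Let $A=\Res_{\LL/\Q}E_\LL$. Then $V(A)$ is the sum of the $V_{f_E\otimes\chi}$ over the characters $\chi$ of $\Gal(\LL/\Q)$, and Theorem \ref{main} applies to each summand. By Lemma \ref{independent} we have $\delta(T)=(1)$ for $T=H^1(A_{\overline{\Q}},\Z_2(1))$.

If $L(A,1)\neq0$, then the Selmer group of $A$ is finite by \cite[Corollary 14.3]{Ka}. If the Selmer group is finite, then Proposition \ref{descent} shows that $L(A,1)\ne0$ and that the $2$-part of the Birch and Swinnerton-Dyer formula holds for $A/\Q$. By \cite[Theorem 1]{Mi} this is equivalent to the same statement for $E/\LL$.
\end{proof}

\end{document}
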